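\documentclass[reqno]{amsproc}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\let\leq=\leqslant
\let\geq=\geqslant
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\ket}[1]{\lvert #1\rangle}

\begin{document}

\title[Entanglement and fluctuations in domain wall melting]{Domain wall melting in the XXZ chain at roots of unity: polylogarithmic entanglement and fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the real-time evolution of the domain wall state of the spin-$1/2$ XXZ chain, which is the Hamiltonian limit of the six-vertex model with domain wall boundary conditions. For $\Delta=\cos\gamma$ with $\gamma/\pi$ rational, we prove that the state at time $t$ is, up to an error smaller than any power of $t$, a matrix product state of bond dimension $\exp(\log^Ct)$. In particular, its entanglement entropy grows at most polylogarithmically, although transport is ballistic and, for $\Delta\neq0$, the model is interacting. We also prove that the number of spins carried across any bond stays within $\log^Ct$ of the value predicted by generalized hydrodynamics. The proof approximates the evolution by a product of higher-spin transfer matrices, and shows that their auxiliary spaces cross the bond almost completely filled.
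\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Integrability often provides exact formulas for a model of finite size. Extracting the large-scale behaviour from such formulas is a separate problem, and it is hardest when the state is not translation invariant.

A standard testing ground is the six-vertex model with domain wall boundary conditions \cite{K,I}. For positive weights much is now known about its arctic curves \cite{CP,Ag}, their fluctuations \cite{LZ}, and the limit shape \cite{BO}. Colomo, Di Giulio and Pronko \cite{CDP} described the model through off-shell Bethe states and obtained integral representations for its correlation functions. One of their stated motivations was the Hamiltonian limit, in which the model becomes the XXZ spin chain evolving from a domain wall. In real time the weights are complex, and the probabilistic tools used for positive weights are lost.

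For $\Delta=0$ the chain consists of free fermions. The wall melts ballistically \cite{ARRS}, while the variance of the transferred magnetization and the entanglement entropy grow only like $\log t$ \cite{AKR,DSVC}. For $\Delta\ne0$ the problem has long been a benchmark for matrix product simulations \cite{GKSS}. Generalized hydrodynamics \cite{CDY,BCDF} led Collura, De Luca and Viti \cite{CDV} to a magnetization profile which, for $\Delta=\cos(\pi q/P)$, depends explicitly on the denominator $P$. Collura, De Luca, Calabrese and Dubail \cite{CDCD} then predicted that the fluctuations around this profile are those of a Luttinger liquid. On this picture the logarithmic growth survives the interaction.

Exact results for $\Delta\neq0$ concern the return amplitude \cite{St} and the left-most particle \cite{STW}, where the long-time asymptotics were left conjectural. Microscopic derivations of hydrodynamic behaviour exist for some other integrable systems \cite{AN,BE,IKFS}. For the entanglement of the melting wall we know of no published bound better than the one valid for every spin chain, which is linear in $t$ \cite{BHV}.

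In the present paper we prove the predicted logarithmic growth, as an upper bound and up to the power of the logarithm, at every root of unity. The entanglement and the fluctuations of the transferred magnetization are both bounded by $\log^Ct$. The profile of \cite{CDV} comes out along the way. We do not obtain the expected exponent $C=1$ or the Luttinger parameter, and we say nothing about irrational $\gamma/\pi$.

As in \cite{CDP}, we cut the lattice and work with off-shell Bethe states. We do not compute their components, however. A transfer matrix with an $n$-dimensional auxiliary space carries at most $n-1$ particles across a bond. We approximate the evolution by a product of transfer matrices for which this trivial bound is nearly sharp. Few auxiliary states can then occur at the bond, and this bounds the entanglement.

Several ingredients are borrowed. The transfer matrices with complex spin, and the charges $Z$ derived from them, are those of \cite{PI,PPSA}. The strings are those of Takahashi and Suzuki \cite{TS}. For the Plancherel theory of the infinite chain see \cite{BG}; we derive directly the part we need. Counting strings with higher-spin transfer matrices is the string-charge duality of \cite{IQDB,DCD}. Our use of the Yang--Baxter relation to bound currents is close to Pozsgay's construction of current operators \cite{Po}.

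The paper is organized as follows. Section 2 contains the definitions, the main result, and the transfer matrices. In section 3 we describe their joint spectrum, and show that all but two types of strings are rare. In section 4 we construct the approximation, which bounds the transferred magnetization from above. The matching lower bound is proved in section 5, and the entanglement is treated in section 6. Two technical lemmas are proved in the appendices.

\section{The model}

In this section we state the result, reduce it to finite systems, and introduce the operators used in the proof.

\subsection{The domain wall state}

The Hamiltonian is $H=\sum_{j\in\mathbb Z}H_j$, with
\[
H_j=S^1_jS^1_{j+1}+S^2_jS^2_{j+1}+\Delta\big(S^3_jS^3_{j+1}-\tfrac14\big),\qquad
\Delta=\cos\gamma,\quad \gamma=\frac{\pi q}{P},
\]
where $0<q<P$ are coprime integers. We regard up spins as particles. In the domain wall state $\Psi$ the sites $j\leq0$ are occupied and the others are empty. We work in the Hilbert space spanned by the configurations which differ from $\Psi$ at finitely many sites, and write $\Psi_t=e^{-\rmi tH}\Psi$.

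The \emph{cut} $x$ separates the sites $j\leq x$ from the sites $j>x$. The \emph{height} $h_x$ is the number of particles to the right of the cut. Put
\begin{equation}\label{hydro}
\hh(\zeta)=\frac{P}{2\pi}\int_{-\pi/P}^{\pi/P}
\Big(\frac{\sin\gamma}{\sin(\pi/P)}\,\sin p-\zeta\Big)_+\rmd p .
\end{equation}
For $|\zeta|<\sin\gamma$ we have $-\hh'(\zeta)=\frac12-\frac{P}{2\pi}\arcsin\big(\zeta\sin(\pi/P)/\sin\gamma\big)$, which is the density profile predicted in \cite{CDV}.

\begin{theorem}\label{main}
There is a constant $C=C(\gamma)$ such that the following holds for every $A>0$, all sufficiently large $t$, and all $x\in\mathbb Z$.
\begin{enumerate}
\item[(i)] In the state $\Psi_t$, the probability that $|h_x-t\,\hh(x/t)|>\log^Ct$ is at most $t^{-A}$.
\item[(ii)] There is a vector within distance $t^{-A}$ of $\Psi_t$ whose Schmidt rank at the cut $x$ is at most $\exp(\log^Ct)$.
\end{enumerate}
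\end{theorem}

\begin{corollary}\label{cor}
With a larger $C$, and for large $t$, the variance of $h_x$ and the von Neumann entanglement entropy at the cut $x$ are at most $\log^Ct$. Moreover, $\Psi_t$ is within $t^{-A}$ of a matrix product state of bond dimension at most $\exp(\log^Ct)$.
\end{corollary}

\subsection{Conventions and finite systems}\label{finite}

Constants $c,C>0$ depend only on $\gamma$. The letter $\ell$ stands for a quantity bounded by $\log^Ct$, where $C$ may change from one occurrence to the next. A quantity is \emph{negligible} if it is $O(t^{-A})$ for every $A$, uniformly in $x$. We write $\approx$ for equality up to a negligible error.

Let $M=\lceil t^2\rceil$ and $N=3M$. Let $\phi_t$ be the domain wall evolved on the open chain $\Lambda=\{1-M,\dots,M\}$. Let $\Psi_N$ be the \emph{block} of $N$ particles on the sites $1-N,\dots,0$ of an otherwise empty line.

By the Lieb--Robinson bound \cite{LR}, a site at distance $y\geq Ct$ from the initial walls differs from its initial value with probability at most $e^{-cy}$. Since $H_j$ annihilates aligned spins, Duhamel's formula lets us remove the two bonds at the ends of $\Lambda$. Thus, up to negligible errors, both $\Psi_t$ and $e^{-\rmi tH}\Psi_N$ are tensor products of $\phi_t$ with a unit vector outside $\Lambda$, in which the sites $j>M$ are empty. We pass freely between the three systems.

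Let $J$ be the reflection $j\mapsto1-j$ combined with the reversal of all spins. It fixes $\phi_t$ and exchanges $h_x+x$ with $h_{-x}$.

It suffices to prove Theorem \ref{main} for
\begin{equation}\label{xrange}
x\in2P\mathbb Z,\qquad |x|\leq t\sin\gamma-1 .
\end{equation}
Indeed, moving the cut by one site changes the height by at most $1$, and the rank by at most a factor $2$. At the largest $x$ in \eqref{xrange} we have $t\hh(x/t)=O(1)$. Beyond it there are then at most $\ell$ particles, and their states in $\Lambda$ span a space of dimension at most $e^\ell$. The other side follows by applying $J$.

\subsection{Quantum inverse scattering method formulation}

Let $\mathcal H_N$ be the space of $N$ particles on $\mathbb Z$. An operator is \emph{right-moving} if it never decreases any height. It has \emph{range} $b$ if it never changes any height by more than $b$.

Put $\alpha=\pi/2P$, and let $|y|_\pi$ be the distance from $y$ to $\pi\mathbb Z$. We split the cylinder $\mathbb C/\rmi\pi\mathbb Z$ into the strip
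\[
\Sigma=\{v:\ |\Im v|_\pi<\alpha\}
\]
and its closed complement $\Omega$. We write $v_0=\rmi\pi/2$.

For complex $\lambda,\theta$ set
\[
\mu=\lambda+\rmi\theta/2,\qquad \mu'=\lambda-\rmi\theta/2+\rmi\gamma,\qquad
c_k^2=\sin(k\gamma)\sin(k\gamma-\theta),
\]
and let $n\leq P$ be the least positive integer with $c_n=0$. The auxiliary space has the orthonormal basis $\ket k$, $0\leq k<n$, and we call $k$ the \emph{load}. The $L$-operator conserves the sum of the load and the occupation of the site. On the span of $\ket{k,0}$ and $\ket{k-1,1}$ it is
\begin{equation}\label{Lop}
\frac1{\cosh\mu}
\begin{pmatrix}\cosh(\mu-\rmi k\gamma)&c_k\\-c_k&\cosh(\mu'+\rmi(k-1)\gamma)\end{pmatrix},
\end{equation}
where for $k=0$ and $k=n$ only the relevant diagonal entry is kept.

This is the usual $L$-operator of a highest weight module. It satisfies the RLL relation with the six-vertex $R$-matrix \cite{KBI,PI}. For $\theta=2\gamma-\pi$ we have $n=2$, and \eqref{Lop} is that $R$-matrix, with weights $\sinh(\lambda+\rmi\gamma):\sinh\lambda:\rmi\sin\gamma$, times a sign for an occupied site. An inhomogeneity $\xi$ at a site means that $\lambda$ is replaced there by $\lambda-\xi$.

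The transfer matrix $A(\mu,\mu')$ on $\mathcal H_N$ is defined as follows. The auxiliary space enters empty on the far left, crosses the sites from left to right, and leaves empty. The load at a cut equals the increase of the height there. Hence $A$ is right-moving, has range $n-1$, and at any cut is a sum of tensor products
\begin{equation}\label{mpo}
A=\sum_{k=0}^{n-1}A^\leq_k\otimes A^>_k,
\end{equation}
in which the $k$th term raises the height by $k$. The matrix elements involve only the squares $c_k^2$. They are linear combinations of $e^{(N-2j)\mu'}$, $0\leq j\leq N$.

Suppose that
\begin{equation}\label{domain}
|\Im\mu-k\gamma|_\pi>|\Im\mu|_\pi,\qquad 0<k<n .
\end{equation}
Then a nonzero load crosses an empty site with a weight of modulus less than one. The matrix elements therefore decay exponentially in the total displacement of the particles, so $A$ is bounded and analytic in its parameters. Condition \eqref{domain} holds for all $\mu'$ if $\mu\in\Sigma$. If $\mu'\equiv\mu-\rmi r\gamma$ with $0<r<P$, then $n=r+1$, and \eqref{domain} defines a strip containing $\Sigma$.

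All these operators commute, and for $\mu,\mu'\in\Sigma$
\begin{equation}\label{cocycle}
A(\mu,\mu)=1,\qquad A(\mu,\mu')A(\mu',\mu'')=A(\mu,\mu'').
\end{equation}
To see this, take a finite chain with inhomogeneities $\xi_j$. There $A$ is triangular, and its diagonal entries are the products of $\cosh(\mu'-\xi_j)/\cosh(\mu-\xi_j)$ over the occupied sites. By the RLL relation it commutes with the family with $n=2$, whose joint spectrum is simple for generic $\xi_j$. This proves the identities on finite chains, for all $\xi_j$ by continuity. By triangularity, each matrix element of an identity on $\mathbb Z$ involves only a finite interval.

Call a pair $(n,\theta)$ \emph{admissible} if
\[
0<|\theta|<\pi,\qquad n\gamma\equiv\theta\pmod\pi,\qquad
|k\gamma-\theta/2|_\pi>|\theta|/2\quad(0<k<n).
\]
If $\lambda$ is real, and either $(n,\theta)$ is admissible or $n=P$ and $|\theta|<2\alpha$, we call $T(\lambda)=A(\mu,\mu')$ a \emph{probe}. In these cases $c_k^2=\sin^2(k\gamma-\theta/2)-\sin^2(\theta/2)>0$ for $0<k<n$, so \eqref{Lop} is unitary. The auxiliary space empties completely in the vacuum, under both $L$ and $L^{-1}$. Hence probes are unitary. We put
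\[
X(\lambda)=-\rmi\,T(\lambda)^\dagger\partial_\lambda T(\lambda),
\]
which has range $P-1$. Let $T_2$, $X_2$ correspond to $(2,2\gamma-\pi)$, and let $\mathcal S$ be the shift to the right. The standard trace identities read
\begin{equation}\label{trace}
T_2(0)=(-1)^N\mathcal S,\qquad e^{-\rmi tH}=e^{\rmi\tau X_2(0)},\qquad \tau=\tfrac12\,t\sin\gamma .
\end{equation}

\section{The spectrum of the transfer matrices}

In this section we show that the joint spectrum consists of strings, and that the block contains essentially only two types of them.

\subsection{Strings}

For an admissible pair $(m,\vartheta)$ and a real $u$, the \emph{string} of type $(m,\vartheta)$ and centre $u$ consists of the $m$ roots
\[
u-\rmi\vartheta/2+\rmi k\gamma,\qquad k=1,\dots,m .
\]
The \emph{principal} types are $(n_1,2\alpha)$ and $(n_2,-2\alpha)$, where $n_1+n_2=P$. We call them types $1$ and $2$. Two such strings with the same centre together fill the $P$ points $u+\rmi\alpha+2\rmi\alpha\mathbb Z$. The last root of type $1$ is $u+\rmi\alpha$, and that of type $2$ is $u-\rmi\alpha$. The remaining roots of each string are symmetric under complex conjugation.

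All other types are called \emph{outer}. They have $|\vartheta|\geq4\alpha$, so their roots satisfy $|\Im v|_\pi\geq2\alpha$.

\begin{proposition}\label{strings}
The probes generate a commutative $C^*$-algebra which contains all $A(\mu,\mu')$ satisfying \eqref{domain}. Its spectral measures are carried by unions of strings with $N$ roots $v_1,\dots,v_N$ in total, on which
\begin{equation}\label{Q}
A(\mu,\mu')=\frac{Q(\mu')}{Q(\mu)},\qquad Q(\mu)=\prod_{a=1}^N\sinh(\mu-v_a).
\end{equation}
\end{proposition}

\begin{proof}
The first claim follows by analytic continuation from the probes with $n=P$. For a character $\chi$ of the algebra put $Q(\mu')=\chi(A(0,\mu'))$. This function has $N$ roots, some possibly at $\pm\infty$. By \eqref{cocycle} it has no roots in $\Sigma$, and $\chi(A(\mu,\mu'))=Q(\mu')/Q(\mu)$.

As $\lambda\to\pm\infty$, the probes converge strongly to $e^{\pm\rmi(\gamma-\theta)N}$, because their diagonal matrix elements do. Since $\theta$ can be varied, infinite roots occur with spectral measure zero.

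Put $Q^*(\mu)=\overline{Q(\bar\mu+\rmi\gamma)}$. Unitarity says that $Q/Q^*$ is invariant under the shift by $\rmi(\gamma-\theta)$ for every $|\theta|<2\alpha$. So this ratio is constant, and the roots are symmetric under $v\mapsto\bar v+\rmi\gamma$.

For each $j\geq1$, split the set of roots of multiplicity at least $j$ into maximal chains with step $\rmi\gamma$. A closed chain has $P$ points with spacing $2\alpha$ and avoids $\Sigma$, so it is a pair of principal strings. Consider a chain $p_k=p_0+\rmi k\gamma$, $1\leq k\leq r<P$, and put $y_k=|\Im p_k|_\pi$.

Suppose that $y_k<y_0$ for some $k\leq r$, and take the least such $k$. Then $\mu=p_k$ satisfies \eqref{domain} with $n=k+1$, so $Q(\mu-\rmi k\gamma)/Q(\mu)$ is regular there. Thus $p_0$ has multiplicity at least $j$, contradicting maximality. Hence $y_0=\min_{0\leq k\leq r}y_k$. The symmetry of the roots gives the same for $y_r$. Cutting the chain wherever the minimum is attained splits it into strings.
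\end{proof}

We call the value of an operator on the spectrum its \emph{symbol}. Our symbols will be products or sums over strings, and we then speak of the symbol on one string.

\subsection{Counting the outer strings}

Let the probe $(n,\theta)$ be admissible or equal to $(P,0)$, and put $\beta_k=k\gamma-\theta/2$. On a string $(m,\vartheta)$ the product \eqref{Q} telescopes to
\begin{equation}\label{symbol}
T(\lambda)=\pm\prod_{k=1}^{n-1}
\frac{\sinh(\lambda-u-\rmi\beta_k-\rmi\vartheta/2)}{\sinh(\lambda-u-\rmi\beta_k+\rmi\vartheta/2)} .
\end{equation}
Write $\vartheta=2\sigma\varkappa$ with $\sigma=\pm1$, $\varkappa>0$, and put $b_k=|\beta_k|_\pi$. Since $\beta_{n-k}\equiv-\beta_k$, the symbol of $X(\lambda)$ is
\[
\frac\sigma2\sum_k\big(w_{b_k+\varkappa}-w_{b_k-\varkappa}\big)(\lambda-u),\qquad
w_y(s)=\frac{2\sin2y}{\cosh2s-\cos2y}.
\]
For $0<y<\pi$ the Fourier transform of $w_y$ is $2\pi\sinh\omega(\frac\pi2-y)/\sinh\frac{\pi\omega}2$. Also $w_{-y}=-w_y$. So the transform of the symbol is
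\begin{equation}\label{fourier}
-2\pi\sigma\bigg[\frac{\sinh\omega\varkappa}{\sinh(\pi\omega/2)}\,\mathcal C(\omega)
-\sideset{}{'}\sum_{b_k\leq\varkappa}\cosh\omega(\varkappa-b_k)\bigg],
\quad \mathcal C(\omega)=\sum_k\cosh\omega\big(\tfrac\pi2-b_k\big).
\end{equation}
The prime means that terms with $b_k=\varkappa$ have weight $\frac12$. For $X_2$ we have $\mathcal C=1$, and the primed sum is empty.

\begin{lemma}\label{count}
Let $f$ be a bounded Borel function of the type and centre of an outer string, and let $K[f]$ be its sum over the outer strings. Then $K[f]$ has range $P-1$.

If $f$ is a Gaussian on one type and zero on the others, then $K[f]=\sum\int g(\lambda)X(\lambda)\,\rmd\lambda$. The sum is over a fixed finite set of probes of the kind just considered, and each $g$ is a fixed linear combination of imaginary translates of $f$.
\end{lemma}

\begin{proof}
A pair $(m,\vartheta)$ is admissible when no $k\gamma$ with $0<k<m$ falls, modulo $\pi$, in the closed interval between $0$ and $\vartheta$. By the theory of continued fractions, such pairs are produced by the subtractive Euclidean algorithm. It starts from $(1,\gamma)$ and $(1,\gamma-\pi)$. Given $(a,\delta_+)$ and $(b,-\delta_-)$ with $\delta_+\ne\delta_-$, it discards the pair with the larger $\delta$ and adds $(a+b,\delta_+-\delta_-)$. It stops at the principal types. The outer types are the discarded ones, and their values of $|\vartheta|$ strictly decrease.

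At each stage, $\delta_\pm$ are the distances from $0$ to the nearest points $k\gamma$, $0<k<a+b$, on the two sides. Consider the probe $(a+b,\delta_+-\delta_-)$, which at the last stage is $(P,0)$. Its least $b_k$ equals $(\delta_++\delta_-)/2$, attained only at $k=a,b$. After the first stage, $\delta_++\delta_-$ is the value of $|\vartheta|$ for the type just discarded.

Take this probe, and subtract from $\int fX$ the integral of $X_2$ against $f$ transformed by the multiplier $\mathcal C$. By \eqref{fourier}, the resulting symbol is $2\pi\sigma f(u)$ on the type just discarded. It vanishes on all types with smaller $\varkappa$, including the principal ones. On types discarded earlier it is a combination of imaginary translates of $f$. Solving this triangular system gives the second claim.

The first claim follows for Gaussians. It extends to all $f$, because the range is preserved under linear combinations and bounded pointwise limits of symbols.
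\end{proof}

Given $u_*$ with $1\leq u_*\leq\ell$, we write $K=K[f]$ for $f(u)=e^{1-u^2/u_*^2}$ on every outer type. Then $K\geq0$, and $K$ dominates the number of outer strings with $|u|\leq u_*$.

\begin{lemma}\label{few}
In the state $\Psi_N$, the probability that $K>R$ is at most $e^{-R^2/\ell}$ for all $R\geq\ell$.
\end{lemma}

\begin{proof}
Take one of the probes in Lemma \ref{count}, at a complex point with $|\Im\lambda|\leq c$ and $|\Re\lambda|\leq\ell$. Along a stretch of empty sites the load can only decrease, and along a stretch of occupied sites it can only increase. The extreme load, $0$ or $n-1$ respectively, has weight $\pm1$ per site. By \eqref{Lop}, every other load has weight of modulus at most $1-e^{-\ell}$. So the sum of the moduli of the amplitudes for crossing one stretch is at most $e^\ell$.

A configuration which differs from the block at $d$ sites has at most $2d+3$ stretches. One application of $T(\lambda)$ increases $d$ by at most $2P$. Bounding the norm by the sum of the moduli of the coefficients, we get
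\[
\|T(\lambda)^j\Psi_N\|\leq e^{\ell j^2},\qquad j\geq1 .
\]
Unitarity on the real line gives $|T(\bar\lambda)|=|T(\lambda)|^{-1}$. Therefore $Y=\log|T(\lambda)|$ satisfies $\langle e^{s|Y|}\rangle\leq e^{\ell s^2}$ for $s\geq1$.

The symbol of $Y$ is harmonic in $\lambda$, and $-X$ is its normal derivative on the real line. So $|X(\lambda)|$ is bounded by $C$ times the mean of $|Y|$ over a small circle. The densities $g$ in Lemma \ref{count} have integral at most $\ell$, and their tails beyond $u_*\log t$ are negligible, while $\|X\|\leq CN$. Jensen's inequality now gives $\langle e^{sK}\rangle\leq e^{\ell s^2}$ for $s\geq1$.
\end{proof}

\subsection{Cutting the chain}

Let $O$ be an operator defined for all particle numbers. We denote by $O_\leq$ and $O_>$ its compressions to the states supported on one side of a cut, each acting as the identity on the other side. The following lemma is proved in appendix \ref{appA}.

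\begin{lemma}\label{cut}
For every probe, $\|X-X_\leq-X_>\|\leq C/\delta$, uniformly in $\lambda$ and in the number of particles. Here $\delta=\dist(\mu,\partial\Sigma)$ if $n=P$, and $\delta=1$ otherwise.
\end{lemma}

Together with Lemma \ref{count}, this gives
\begin{equation}\label{Kcut}
K=K_\leq+K_>+E,\qquad \|E\|\leq\ell,
\end{equation}
where $E$ changes the height at the cut by less than $P$.

For $\mu\in\Sigma$ put
\[
Z(\mu)=\partial_{\mu'}A(\mu,\mu')\big|_{\mu'=\mu}=\sum_a\coth(\mu-v_a).
\]
By \eqref{mpo}, $Z=Z_\leq+Z_>+Z_{\rm cut}$, where $Z_{\rm cut}$ raises the height by an amount between $1$ and $P-1$. The symmetry of the roots gives $X=\rmi(Z-Z^\dagger)$ for the probes with $n=P$. Thus $\rmi Z_{\rm cut}$ is the part of $X$ which raises the height, and
\begin{equation}\label{Zcut}
\|Z_{\rm cut}(\mu)\|\leq C/\dist(\mu,\partial\Sigma).
\end{equation}
More generally, for a complex measure $\nu$ on $\Sigma$ we write
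\begin{equation}\label{psi}
\psi(v)=c_0+\int\coth(\mu-v)\,\rmd\nu(\mu),\qquad Z_\psi=\sum_a\psi(v_a).
\end{equation}

\section{Approximating the evolution}

In this section we approximate $U=\mathcal S^{-x}e^{-\rmi tH}$ on the block. The shift moves the cut $x$ to the origin, and here $h$ denotes $h_0$.

\subsection{The phase on principal strings}

Define $p(u)$ by $e^{\rmi p(u)}=\cosh(u+\rmi\alpha)/\cosh(u-\rmi\alpha)$ and $p(0)=0$. It increases from $-\pi/P$ to $\pi/P$. By \eqref{trace} and \eqref{symbol}, the symbol of $U$ is $e^{\rmi\varphi(u)}$ on type $1$ and $e^{-\rmi\varphi(u)}$ on type $2$, where $\varphi=-\tau p'-xp$. A computation gives
\begin{equation}\label{phi}
\varphi'=\Big(t\,\frac{\sin\gamma\,\sin p}{\sin(\pi/P)}-x\Big)p'
=2\sin2\alpha\,\frac{t\sin\gamma\sinh2u-x(\cosh2u+\cos2\alpha)}{(\cosh2u+\cos2\alpha)^2}.
\end{equation}
By \eqref{xrange}, $\varphi'$ has one real zero $u_0$, and $|u_0|\leq C\log t$. Comparing with \eqref{hydro},
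\begin{equation}\label{winding}
\frac P{2\pi}\big(\varphi(+\infty)-\varphi(u_0)\big)=t\,\hh(x/t).
\end{equation}
Since $2P$ divides $x$, the symbol of $U$ on any string is $1+O(te^{-2|u|})$.

Put
\[
d(u)=\min\big(1,\max(|\Re u-u_0|,1/t)\big),\qquad
\mathcal D_c=\{u:\ |\Im u|<c\,d(u)\}.
\]
Note that $\int\rmd u/d(u)$ over an interval of length $\ell$ is at most $\ell$. We call a function $r$ \emph{tame} if, for some $c$, it is analytic in $\mathcal D_c$ and satisfies there
\[
|r|\leq\ell,\qquad |r(u)-r(\pm\infty)|\leq e^{\ell\mp c\Re u}.
\]
The following lemma is proved in appendix \ref{appB}.

\begin{lemma}\label{tame}
Let $r_+,r_-$ be real tame functions with a common limit at each end. Let $V$ be the bounded harmonic function on $\Omega$ with $V(u\pm\rmi\alpha)=r_\pm(u)$. Then $V\approx V(\pm\infty)$ for $\pm\Re v\geq\ell$. Moreover, $V\approx\Re\psi$ uniformly on $\Omega$, where $\psi$ has the form \eqref{psi} and:
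\begin{enumerate}
\item[(a)] $|c_0|+\int|\rmd\nu(\mu)|/\dist(\mu,\partial\Sigma)\leq\ell$;
\item[(b)] for $|\kappa|\leq1$, the operator $e^{\kappa Z_\psi}$ equals, up to a factor $\approx1$, a constant times a product of at most $\ell$ operators $A(\mu,\mu')$ with $\mu\in\Sigma$.
\end{enumerate}
\end{lemma}

Next we factor $e^{\rmi\varphi}$ into the unimodular functions $b_z(u)=\sinh(u-z)/\sinh(u-\bar z)$. The device is a Frostman shift \cite{Ga}.

\begin{lemma}\label{blaschke}
There are finite multisets $\mathcal Z_\pm$ in $\{0<\Im z\leq\alpha/2,\ |\Re z|\leq C\log t\}$, and a tame function $r$, such that on the real line
\[
e^{\rmi\varphi}\approx e^{r}\prod_{z\in\mathcal Z_+}b_z\prod_{z\in\mathcal Z_-}b_z^{-1}.
\]
Moreover, $P|\mathcal Z_+|\leq t\hh(x/t)+\ell$, $\ |\mathcal Z_-|\leq Ct$, and $\sum_{z\in\mathcal Z_\pm}\Im z\leq\ell$.
\end{lemma}

\begin{proof}
As a function of $e^{2u}$, the numerator in \eqref{phi} has one positive and one negative root. Hence, for $|\Im u|\leq\pi/8$,
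\[
|\varphi'|\leq Cte^{-2|\Re u|},\qquad |\varphi''/\varphi'|\leq C/\min(1,|u-u_0|).
\]
Fix $c\leq\alpha/2$ so small that $|\varphi'(u)/\varphi'(\Re u)-1|\leq\frac12$ on $\overline{\mathcal D_c}$, outside the waist $|\Re u-u_0|<1/t$. There $\Im\varphi$ has the sign of $\Im u\,(\Re u-u_0)$, and on the boundary $|\Im\varphi|\geq\frac c3\,d\,|\varphi'|$. In the waist, $\Im\varphi$ is bounded.

Let $\epsilon$ be uniformly distributed in the annulus $1\leq|\epsilon|e^{\log^2t}\leq2$, and put
\[
B=\frac{e^{\rmi\varphi}+\epsilon}{1+\bar\epsilon e^{\rmi\varphi}} .
\]
On the real line $|B|=1$ and $B\approx e^{\rmi\varphi}$. In the upper half of $\mathcal D_c$, the zeros of $B$ lie to the right of the waist and the poles to the left. Call them $\mathcal Z_+$ and $\mathcal Z_-$. They satisfy $|\Re z|\leq C\log t$.

For every $w$, the mean of $|w|/|w+\epsilon|$ is at most $C\min(1,|w|e^{\log^2t})$. So on $\partial\mathcal D_c$ the mean of $|B'/B|$ is at most
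\[
C|\varphi'|\min\big(1,e^{\log^2t-|\Im\varphi|}\big)\leq\min\big(C|\varphi'|,\ \ell/d\big).
\]
We may therefore fix $\epsilon$ with
\begin{equation}\label{bdry}
\int_{\partial\mathcal D_c}(1+|z|)\,|B'/B|\,|\rmd z|\leq\ell .
\end{equation}
The same bound holds on the vertical segment of $\mathcal D_c$ through $u_0$.

The argument principle in the upper right quarter of $\mathcal D_c$, together with \eqref{winding}, gives the bound on $|\mathcal Z_+|$. The upper left quarter gives the bound on $|\mathcal Z_-|$. Integrating $zB'/B$ around the right half gives $2\pi\rmi\sum_{\mathcal Z_+}(z-\bar z)$, so $\sum_{\mathcal Z_+}\Im z\leq\ell$. The left half treats $\mathcal Z_-$.

Finally, $e^r=B\prod_{\mathcal Z_+}b_z^{-1}\prod_{\mathcal Z_-}b_z$ has no zeros or poles in $\mathcal D_c$. By residues,
\[
r'(u)=\frac1{2\pi\rmi}\oint_{\partial\mathcal D_c}\frac{B'(z)}{B(z)}\coth(z-u)\,\rmd z .
\]
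Thus $|r'|\leq\ell/d$ in $\mathcal D_{c/2}$. For $|\Re u|\geq C\log t$ the definition gives directly $|r'|\leq t^Ce^{-2|\Re u|}$. Hence $r$ is tame.
\end{proof}

\subsection{From the factors to transfer matrices}

For $0<\Im z\leq\alpha/2$ define
\begin{equation}\label{block}
F_z=A(z-\rmi\alpha,\,z+\rmi\alpha)\,A(\bar z+\rmi\alpha,\,\bar z-\rmi\alpha).
\end{equation}
The two first arguments lie in $\Sigma$. Since $2\alpha\equiv n_1\gamma\equiv-n_2\gamma$, the two factors have ranges $n_2$ and $n_1$. So $F_z$ is right-moving and has range $P$.

Each root $v$ contributes $b_z(v-\rmi\alpha)/b_z(v+\rmi\alpha)$ to the symbol of $F_z$. This tends to $1$ as $\Re v\to\pm\infty$. Its product over a pair of principal strings with the same centre telescopes to $1$. Hence the symbols on types $1$ and $2$ are reciprocal.

On type $1$ the symbol is $b_z(u)$ times fewer than $2P$ factors $b_z(u+2\rmi j\alpha)^{\pm1}$ with $j\not\equiv0\pmod P$. The logarithm of each such factor is analytic and $O(\Im z)$ for $|\Im u|\leq\alpha/2$. On an outer string, the logarithm of the whole symbol is $O(\Im z)$.

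\begin{proposition}\label{approx}
We have $U\Psi_N\approx F_+\Phi$, where $\Phi$ is supported on $h\leq\ell$, and $F_+$ is a product of $m$ operators \eqref{block} with $Pm\leq t\hh(x/t)+\ell$.
\end{proposition}

\begin{proof}
Put $F_\pm=\prod_{z\in\mathcal Z_\pm}F_z$. Since $\sum\Im z\leq\ell$, Lemma \ref{blaschke} shows that on type $1$ the ratio of the symbols of $U$ and $F_+F_-^\dagger$ is $\approx e^{r}$, with a new tame function $r$. On type $2$ the ratio is $\approx e^{-r}$.

Both symbols tend to $1$ at infinity, so $r(\pm\infty)$ are negligibly close to $2\pi\rmi\mathbb Z$. The symbol of $F_{\rmi\alpha/2}$ on type $1$ has a tame logarithm and winds once. Adding at most $\ell$ copies of this operator to $F_+$ or $F_-$, we may assume that $r(\pm\infty)=0$.

Write $r=r_1+\rmi r_2$ with real tame $r_j$. Apply Lemma \ref{tame} with the boundary values $\pm r_j$, obtaining $V_j$ and $\psi_j$. The function $V_j$ is odd under conjugation. Its sum over a principal string therefore comes from the last root alone, and equals $r_j(u)$ on type $1$ and $-r_j(u)$ on type $2$. So
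\[
G=\exp\big(\Re Z_{\psi_1}+\rmi\Re Z_{\psi_2}\big)
\]
has the symbols $\approx e^{\pm r}$ on the principal strings. Here $\Re Z=(Z+Z^\dagger)/2$. By Lemma \ref{tame}(b), $G$ equals an operator $\tilde G$ of range $\ell$, up to a factor $\approx1$.

On an outer string, the symbol of $F_+F_-^\dagger G$ has modulus between $e^{-\ell}$ and $e^\ell$. It is $\approx1$, as is the symbol of $U$, for $|u|\geq u_*$ with a suitable $u_*\leq\ell$. Therefore
\[
U\approx F_+F_-^\dagger\tilde G\,W,\qquad W=\prod(1+f).
\]
The product is over the outer strings with $|u|\leq u_*$, and $f$ is a function of the type and centre with $|1+f|^{\pm1}\leq e^\ell$.

Let $W_R$ be the sum of the elementary symmetric functions of degree at most $R$ in the values of $f$. By Newton's identities it is a polynomial of degree at most $R$ in the operators $K[f^j]$. By Lemma \ref{count} it has range $PR$. If there are $k$ strings in the product, then $W_R=W$ for $k\leq R$, and $|W_R/W|\leq e^{\ell k}$ always. By the Gaussian tail in Lemma \ref{few}, $W_RW^{-1}\Psi_N\approx\Psi_N$ when $R$ is a sufficiently large power of $\log t$.

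Take $\Phi=F_-^\dagger\tilde GW_R\Psi_N$. Since $h=0$ on $\Psi_N$, and $F_-^\dagger$ never raises $h$, this vector is supported on $h\leq\ell$.
\end{proof}

As $F_+$ has range $Pm$, we conclude that
\begin{equation}\label{upper}
h_x\leq t\hh(x/t)+\ell\quad\text{outside an event of negligible probability.}
\end{equation}

\section{The lower bound on the height}

In this section we show that $\phi_t$ is an approximate eigenvector of $Z_\psi^\dagger$, and that a small height is incompatible with the eigenvalue. Here $h=h_x$, and operators are compressed to $\Lambda$ when they act on $\phi_t$.

\subsection{Two identities}

Let a dot denote the derivative in the inhomogeneity of a site. Differentiating the RLL relation gives
\[
\frac{2}{\rmi\sin\gamma}\,[H_j,L_{j+1}L_j]=\dot L_{j+1}L_j-L_{j+1}\dot L_j .
\]
In the sum over the bonds of $\Lambda$, only the two end terms survive. Let $\bra\phi$ have its first site occupied and its last site empty. In $\bra\phi A$, the last site then has weight $1$, and the first has weight $\cosh(\mu'-\xi)/\cosh(\mu-\xi)$. Differentiating in $\mu'$ at $\mu'=\mu$, we get
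\[
\bra\phi[H,Z_\psi]=-\tfrac{\rmi}2\sin\gamma\;\psi'(v_0)\bra\phi .
\]
The end sites of $\phi_s$, $s\leq t$, have these values up to a negligible error. Also $\bra\Psi Z_\psi=M\psi(v_0)\bra\Psi$, because $Z_\psi$ is right-moving. For $\psi$ satisfying Lemma \ref{tame}(a), integration in time yields
\begin{equation}\label{eigen}
\bra{\phi_t}Z_\psi\approx\big(M\psi(v_0)+\tau\psi'(v_0)\big)\bra{\phi_t}.
\end{equation}

The second identity is a crossing symmetry. The diagonal part of $Z(\mu)$ is $\tanh\mu$ per particle. Since $c_1=0$ at $\mu'=\mu$, each off-diagonal element comes from a single excursion of the load away from $0$. During the excursion, the load $k$ crosses an empty or an occupied site with weight $\cosh(\mu\mp\rmi k\gamma)/\cosh\mu$. The map $J$ reverses the excursion and exchanges these two weights. Hence, for the $M+x$ sites to the left of the cut,
\begin{equation}\label{crossing}
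J(Z_\psi)_\leq J=(M+x)\psi(v_0)-(Z_{\psi^*})_>,\qquad \psi^*(v)=\psi(-v),
\end{equation}
where the right-hand side refers to the cut $-x$.

\subsection{The test function}

For $v=u_0+s+\rmi y\in\Omega$ put
\[
V_{\rm e}(v)=\frac12+\frac1{4\alpha}\int_{y-\alpha}^{y+\alpha}\frac{\sinh2s}{\cosh2s-\cos2y'}\,\rmd y' .
\]
This function is bounded, harmonic, and even under conjugation. The integrand is a Poisson kernel, with mean $\operatorname{sgn}s$ over the circle. The intervals belonging to the roots of a pair of principal strings tile the circle. So the sum of $V_{\rm e}$ over a string of type $j$ with centre $u_0+s$ is
\[
e_j=\frac{n_j}2+\frac P2\,\omega_j\operatorname{sgn}s,\qquad \omega_j\geq0,\quad\omega_1+\omega_2=1 .
\]

Let $V_{\rm o}$ be the bounded harmonic function with the values $\pm b$ on the lines $\Im v=\pm\alpha$, where $b=n_1-e_1$ for $s>0$ and $b=e_1$ for $s<0$. Put $V_0=V_{\rm e}+V_{\rm o}$.

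Let $f_j$ be the sum of $V_0(v)$ over the string of type $j$ with centre $u_0+s$. Let $f_j^*$ be the sum of $V_0(-v)$ over the string of type $j$ with the opposite centre. Then $f_1,f_2=e_1+b,\,e_2-b$ and $f_1^*,f_2^*=e_1-b,\,e_2+b$. This gives
\[
(f_j,f_j^*)=\begin{cases}(n_j,\ P\omega_j),&s>0,\\ (n_j-P\omega_j,\ 0),&s<0.\end{cases}
\]
In both cases
\begin{equation}\label{LP}
f_j\leq n_j,\qquad f_j^*\geq0 .
\end{equation}
On the middle line, $V_0(v_0+u)=\frac12+\frac P{2\pi}p(u-u_0)$. By \eqref{winding}, therefore,
\begin{equation}\label{value}
\tau\,\partial_uV_0(v_0)-xV_0(v_0)=t\hh(x/t).
\end{equation}

Let $V$ be the convolution of $V_0$, in the variable $\Re v$, with the centred Gaussian of variance $t^{-2}$. It still satisfies \eqref{LP}, and it satisfies \eqref{value} up to $O(1)$.

The boundary values of $V_0$ are analytic and bounded for $|\Im u|<c\min(1,|\Re u-u_0|)$. They converge exponentially to $0$ at $-\infty$ and to $1$ at $+\infty$. Deforming the contour of the convolution near $\Re u$ shows that the boundary values of $V$ are tame. Let $\psi$ be given by Lemma \ref{tame}, and write $Z=Z_\psi$. By \eqref{Zcut}, $\|Z_{\rm cut}\|\leq\ell$.

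On the outer strings $V$ is bounded, and it is $\approx0$ or $\approx1$ for $|u|\geq u_*$ with a suitable $u_*\leq\ell$. Take $K$ with this $u_*$. Then Proposition \ref{strings}, \eqref{LP} and \eqref{crossing} give, up to negligible errors, the operator inequalities
\begin{equation}\label{ineq}
\Re Z_>\leq h+CK_>,\qquad \Re Z_\leq\leq(M+x)V(v_0)+CJK_>J .
\end{equation}
The last $K_>$ refers to the cut $-x$.

\subsection{Decay of the lower tail}

Put $\Pi_a=\one_{h\leq a}$ and $\rho(a)=\|\Pi_a\phi_t\|$. We first show that, up to a negligible error,
\begin{equation}\label{Kright}
\|K_>\Pi_a\phi_t\|\leq\ell\,\rho(a+\ell).
\end{equation}

We may replace $\phi_t$ by $\Xi=e^{-\rmi tH}\Psi_N$. The operators $K_\leq$, $K_>$ and $\Pi_a$ commute, and the first two are nonnegative. So \eqref{Kcut} bounds the left-hand side by $\|\Pi_aK\Xi\|+\ell\rho(a+P)$.

Since $K$ commutes with $H$, Lemma \ref{few} shows that $K\leq R$ on $\Xi$ up to a negligible error, for some $R$ with $\log^2t\leq R\leq\ell$. Let $g(y)$ be $y$ times the convolution of $\one_{[-2R,2R]}$ with a Gaussian of variance $\log^2t$. Then $K\Xi\approx g(K)\Xi$, and
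\[
g(K)\approx\int_{-1}^1\hat g(s)\,e^{\rmi sK}\rmd s,\qquad\int|\hat g|\leq\ell .
\]
We now use a Combes--Thomas estimate \cite{CT}. By \eqref{Kcut}, $\|e^{-h}Ke^h-K\|\leq\ell$. For $|s|\leq1$ this gives $\|e^{-h}e^{\rmi sK}e^h\|\leq e^\ell$, and hence
\[
\|\Pi_ae^{\rmi sK}(1-\Pi_{a+D})\|\leq e^{\ell-D}.
\]
Taking for $D$ a larger power of $\log t$ proves \eqref{Kright}. Applying it at the cut $-x$ and using $J\phi_t=\phi_t$, we get the same bound for $JK_>J$.

Now apply \eqref{eigen} to the vector $\Pi_a\phi_t$ and take real parts. The operators $Z_\leq$ and $Z_>$ commute with $\Pi_a$, and $Z_{\rm cut}$ contributes at most $\ell\rho(a)\rho(a+P)$. With \eqref{value}, \eqref{ineq} and \eqref{Kright} we obtain, up to a negligible error,
\[
\big(t\hh(x/t)-a-C\big)\,\rho(a)^2\leq\ell\,\rho(a)\,\rho(a+\ell).
\]
Fix this value of $\ell$, which we may take larger than $C$. For $a\leq t\hh(x/t)-3\ell$ it follows that $\rho(a)\leq\frac12\rho(a+\ell)$, up to a negligible error. Iterating $\log^2t$ times gives
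\begin{equation}\label{lower}
h_x\geq t\hh(x/t)-\ell\quad\text{outside an event of negligible probability.}
\end{equation}
Together with \eqref{upper}, this proves Theorem \ref{main}(i).

\section{Entanglement}

In this section we combine the approximation with the lower bound. We return to the shifted frame of section 4.

Let $\Pi$ be the projection onto the configurations with no particle beyond the site $2M$. By Proposition \ref{approx} and \eqref{lower},
\[
U\Psi_N\approx\one_{h\geq Pm-\ell}\,\Pi F_+\Phi=\one_{h\geq Pm-\ell}\,\Pi F_+\Pi\Phi .
\]
The equality holds because $F_+$ is right-moving.

The vector $\Pi\Phi$ has at most $\ell$ particles on the $2M$ sites to the right of the cut. It is therefore a sum of at most $(2M+1)^\ell$ product vectors, each with a definite height.

Expand each of the $2m$ transfer matrices in $F_+$ by \eqref{mpo}. Their maximal loads add up to $Pm$. A term survives the projection onto $h\geq Pm-\ell$ only if its loads fall short of the maximum by at most $\ell$ in total. There are at most $(2m+1)^\ell$ such terms, and each maps product vectors to product vectors.

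So the approximating vector has Schmidt rank at most $e^\ell$. Contracting it with the unit vector outside $\Lambda$ from section \ref{finite} does not increase the rank. This proves Theorem \ref{main}(ii).

We turn to Corollary \ref{cor}. The sites outside $\Lambda$ contribute negligibly to the variance and, by subadditivity, to the entropy, because of the Lieb--Robinson bound. Inside $\Lambda$ the height varies over an interval of length at most $2M$, so (i) bounds the variance. The dimension is $2^{2M}$, so (ii) and the Fannes inequality \cite{Fa} bound the entropy.

Finally, by \cite{VC}, a state of a finite chain has a matrix product approximation of bond dimension $D$ whose squared error is at most twice the sum, over all cuts, of the Schmidt weights beyond the $D$ largest. For $\phi_t$ there are fewer than $2M$ cuts, and the corollary follows.

We close with a comment on what is missing. The powers of $\log t$ come from the dyadic scales around $u_0$ and from the outer strings. Identifying the Gaussian fluctuations predicted in \cite{CDCD} would require errors $o(\sqrt{\log t})$ in both places. Our constants also depend on $P$, so the argument gives no information on irrational $\gamma/\pi$.

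\appendix

\section{Proof of the cutting estimate}\label{appA}

We prove Lemma \ref{cut}. Send two copies of the auxiliary space along the chain, first one with parameter $0$ and then one with a small real parameter $s$. At one site they act by $\mathbb L=L_2(s)L_1(0)$. A tilde will denote the same objects with the two parameters exchanged.

On empty sites, a nonzero load decreases with probability at least $c\delta$ per site. The first copy is therefore empty after $y$ sites, except with probability $Ce^{-c\delta y}$. The second copy then empties in the same way. Letting the pair cross an empty right half-line thus defines an isometry $\iota$ from the doubled auxiliary space to the states of that half-line. The derivative $\partial_s\mathbb L$ is bounded, and it vanishes when both copies and the site are empty. Summing over the sites gives $\|\partial_s\iota\|\leq C/\delta$, and likewise for $\tilde\iota$.

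Let $\mathcal J$ be the isometry which takes a state of the left half-line to the joint state of that half-line and of the pair, after the pair has entered empty and crossed it. Its range contains $w\otimes\text{(empty)}$ for every auxiliary state $w$. Indeed, the inverse $L$-operators, applied from right to left, also empty the pair.

The two transfer matrices commute. Applying them to states whose right half-line is empty gives $\iota\mathcal J=\tilde\iota\tilde{\mathcal J}$. Inserting between the half-lines one site with a real inhomogeneity $\xi$ gives $\iota\mathbb L\mathcal J=\tilde\iota\tilde{\mathbb L}\tilde{\mathcal J}$.

Put $\check R=\tilde\iota^{\,\dagger}\iota$. Then $\check R\mathcal J=\tilde{\mathcal J}$ and $\check R\mathbb L\mathcal J=\tilde{\mathbb L}\check R\mathcal J$. By the statement on the range of $\mathcal J$, we get $\check R\mathbb L=\tilde{\mathbb L}\check R$ for every $\xi$. Taking $\xi=-\lambda$, the monodromy matrices $\mathcal T$ of any finite interval satisfy
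\[
\check R\,\mathcal T_2(\lambda+s)\mathcal T_1(\lambda)=\mathcal T_2(\lambda)\mathcal T_1(\lambda+s)\,\check R .
\]
Here $\check R$ does not depend on $\lambda$. It equals $1$ at $s=0$, where its derivative has norm at most $C/\delta$.

Differentiate at $s=0$ and use unitarity. This gives
\[
\|\mathcal T_2^\dagger\mathcal T_2'-\mathcal T_1'\mathcal T_1^\dagger\|\leq C/\delta .
\]
The second term acts trivially on the second auxiliary space. So, for an interval $I$, the operator $\mathcal X_I=-\rmi\mathcal T_I^\dagger\mathcal T_I'$ is within $C/\delta$ of $1\otimes B_I$, where $B_I=\bra0\mathcal X_I\ket0$.

Split $I$ at the cut into $I_1$ and $I_2$. Then $\mathcal X_I=\mathcal X_{I_1}+\mathcal T_{I_1}^\dagger\mathcal X_{I_2}\mathcal T_{I_1}$, and $B_{I_2}$ commutes with $\mathcal T_{I_1}$. Hence
\[
\|B_I-B_{I_1}-B_{I_2}\|\leq C/\delta .
\]
Each $B$ annihilates the empty state. Compressing this inequality shows that $B_{I_1}$ and $B_{I_2}$ are within $C/\delta$ of $(B_I)_\leq$ and $(B_I)_>$. As $I$ increases to $\mathbb Z$, the matrix elements of $B_I$ converge to those of $X$. This proves the lemma.

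\section{Rational approximation of tame functions}\label{appB}

We prove Lemma \ref{tame}. The Poisson kernel of a strip decays exponentially, so
\[
|V|\leq\ell,\qquad |V-V(\pm\infty)|\leq e^{\ell\mp c\Re v}.
\]
The reflection formula
\[
V(u\pm\rmi\alpha\mp\rmi y)=2\Re r_\pm(u+\rmi y)-V(u\pm\rmi\alpha\pm\rmi y)
\]
continues $V$ into $\Sigma$, to the depth $c\,d(u)$, with the same bounds. To half of this depth, the gradient of $V$ is at most $\ell/d$ and decays exponentially at the ends.

So $V$ is the real part of an analytic function $\psi$ which is bounded by $\ell$ in the smaller domain and converges exponentially at both ends. Subtract $c_0+c_1\coth(-v)$, with $|c_0|,|c_1|\leq\ell$, to make both limits zero. Represent the remainder by Cauchy's formula with the kernel $\coth(\mu-v)$, over two curves in $\Sigma$ whose distance from $\partial\Sigma$ is comparable to $d(\mu)$. The parts of the curves with $|\Re\mu|\geq\ell$ contribute negligibly, and we drop them.

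Cutting the curves into arcs, we obtain $\psi=c_0+\sum_j\psi_j$ with at most $\ell$ terms of the form $\psi_j=\int\coth(\mu-v)\,\rmd\nu_j(\mu)$. The measure $\nu_j$ has total variation at most $\ell\delta_j$. It is supported in a disc of centre $\mu_j$ and radius $\delta_j\leq\frac14$, and the concentric disc of radius $4\delta_j$ lies in $\Sigma$. This proves (a).

For (b), use the variable $z=\delta_j\coth(\mu_j-v)$, which satisfies $|z|\leq\frac13$ on $\Omega$. By the addition formula for $\coth$, the function $\psi_j$ is analytic and bounded by $\ell$ for $|z|\leq\frac23$. The Taylor polynomial of $e^{\kappa\psi_j}$, of degree a larger power of $\log t$, therefore approximates it on $\Omega$ with negligible relative error.

This polynomial is a constant times a product of factors $\sinh(\mu'-v)/\sinh(\mu_j-v)$. By \eqref{Q}, the product of such a factor over all the roots is $A(\mu_j,\mu')$. All roots lie in $\Omega$, and there are only $N$ of them. So the total relative error is negligible, which proves (b).

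\begin{thebibliography}{99}
\bibitem{K} V. E. Korepin, Calculation of norms of Bethe wave functions, Commun. Math. Phys. 86 (1982), 391.
\bibitem{I} A. G. Izergin, Partition function of the six-vertex model in a finite volume, Sov. Phys. Dokl. 32 (1987), 878.
\bibitem{CP} F. Colomo and A. G. Pronko, The arctic curve of the domain-wall six-vertex model, J. Stat. Phys. 138 (2010), 662.
\bibitem{Ag} A. Aggarwal, Arctic boundaries of the ice model on three-bundle domains, arXiv:1812.03847.
\bibitem{LZ} Y. Liao and J. Zhang, Arctic edge fluctuations of the domain-wall six-vertex model, arXiv:2612.09921.
\bibitem{BO} A. Bufetov and E. Obukhov, The limit shape of uniform alternating sign matrices, arXiv:2612.02173.
\bibitem{CDP} F. Colomo, G. Di Giulio, and A. G. Pronko, Six-vertex model on a finite lattice: integral representations for nonlocal correlation functions, Nucl. Phys. B 972 (2021), 115535.
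\bibitem{ARRS} T. Antal, Z. R\'acz, A. R\'akos, and G. M. Sch\"utz, Phys. Rev. E 59 (1999), 4912.
\bibitem{AKR} T. Antal, P. L. Krapivsky, and A. R\'akos, Phys. Rev. E 78 (2008), 061115.
\bibitem{DSVC} J. Dubail, J.-M. St\'ephan, J. Viti, and P. Calabrese, SciPost Phys. 2 (2017), 002.
\bibitem{GKSS} D. Gobert, C. Kollath, U. Schollw\"ock, and G. Sch\"utz, Phys. Rev. E 71 (2005), 036102.
\bibitem{CDY} O. A. Castro-Alvaredo, B. Doyon, and T. Yoshimura, Phys. Rev. X 6 (2016), 041065.
\bibitem{BCDF} B. Bertini, M. Collura, J. De Nardis, and M. Fagotti, Phys. Rev. Lett. 117 (2016), 207201.
\bibitem{CDV} M. Collura, A. De Luca, and J. Viti, Analytic solution of the domain-wall nonequilibrium stationary state, Phys. Rev. B 97 (2018), 081111.
\bibitem{CDCD} M. Collura, A. De Luca, P. Calabrese, and J. Dubail, Domain wall melting in the spin-$\frac12$ XXZ spin chain: emergent Luttinger liquid with a fractal quasiparticle charge, Phys. Rev. B 102 (2020), 180409.
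\bibitem{St} J.-M. St\'ephan, Return probability after a quench from a domain wall initial state in the spin-1/2 XXZ chain, J. Stat. Mech. (2017), 103108.
\bibitem{STW} A. Saenz, C. A. Tracy, and H. Widom, Domain walls in the Heisenberg--Ising spin-$\frac12$ chain, arXiv:2202.07695.
\bibitem{AN} A. Aggarwal and M. Nicoletti, Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.
\bibitem{BE} V. B. Bulchandani and F. H. L. Essler, Microscopically exact transport equation for the quantum Calogero model, arXiv:2609.03018.
\bibitem{IKFS} T. Ishiyama, T. Kurose, K. Fujimoto, and T. Sasamoto, Exact anomalous current fluctuations in the strong-anisotropy limit of the XXZ chain, arXiv:2609.37512.
\bibitem{BHV} S. Bravyi, M. B. Hastings, and F. Verstraete, Phys. Rev. Lett. 97 (2006), 050401.
\bibitem{PI} T. Prosen and E. Ilievski, Families of quasi-local conservation laws and quantum spin transport, arXiv:1306.4498.
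\bibitem{PPSA} R. G. Pereira, V. Pasquier, J. Sirker, and I. Affleck, Exactly conserved quasilocal operators for the XXZ spin chain, arXiv:1406.2306.
\bibitem{TS} M. Takahashi and M. Suzuki, Prog. Theor. Phys. 48 (1972), 2187.
\bibitem{BG} D. Babbitt and E. Gutkin, The Plancherel formula for the infinite XXZ Heisenberg spin chain, Lett. Math. Phys. 20 (1990), 91.
\bibitem{IQDB} E. Ilievski, E. Quinn, J. De Nardis, and M. Brockmann, J. Stat. Mech. (2016), 063101.
\bibitem{DCD} A. De Luca, M. Collura, and J. De Nardis, Phys. Rev. B 96 (2017), 020403.
\bibitem{Po} B. Pozsgay, Algebraic construction of current operators in integrable spin chains, Phys. Rev. Lett. 125 (2020), 070602.
\bibitem{LR} E. H. Lieb and D. W. Robinson, Commun. Math. Phys. 28 (1972), 251.
\bibitem{KBI} V. E. Korepin, N. M. Bogoliubov, and A. G. Izergin, \emph{Quantum Inverse Scattering Method and Correlation Functions}, Cambridge University Press, 1993.
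\bibitem{Ga} J. B. Garnett, \emph{Bounded Analytic Functions}, Academic Press, 1981.
\bibitem{CT} J. M. Combes and L. Thomas, Commun. Math. Phys. 34 (1973), 251.
\bibitem{Fa} M. Fannes, Commun. Math. Phys. 31 (1973), 291.
\bibitem{VC} F. Verstraete and J. I. Cirac, Matrix product states represent ground states faithfully, Phys. Rev. B 73 (2006), 094423.
\end{thebibliography}

\end{document}
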